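\documentclass[10pt]{amsproc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{qu}[thm]{Question}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ord}{\operatorname{ord}}

\title{Folded chains and Brill--Noether theory in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

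\begin{document}

\begin{abstract}
Brill--Noether loci of vector bundles can be reducible or too large, even on a general curve. We prove that this cannot happen in small codimension: on a general curve of genus $g$, every nonempty Brill--Noether locus of rank $n$ bundles with expected codimension at most $(n-1)g$ is irreducible, reduced and Cohen--Macaulay, of the expected dimension. We also prove that the Petri map is injective away from a locus of codimension greater than $(n-1)g$. These statements hold on the stack of all bundles, where the range is asymptotically optimal. The proof folds a chain of $n$ copies of a twice-marked curve onto that curve, and shows that direct images of line bundles from a smoothing of the chain meet every closed locus of codimension at most $(n-1)g$.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

How many conditions does it take for a vector bundle on a general curve to have $k$ independent sections? For line bundles, the answer is what a count of minors suggests. The locus in question has codimension $h^0 \cdot h^1$ \cite{GH}, it is singular only where there are still more sections \cite{Gie}, and it is irreducible unless it is finite \cite{FL}.

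In higher rank the minors make a prediction just as readily, but each of these three statements has counterexamples; see the survey \cite{GT}. Deciding when they are true is among the basic open problems of the subject \cite{New}. Much is known about producing \emph{one} component of the right dimension, beginning with the work of Teixidor i Bigas \cite{Tei91}. The difficulty is to rule out other components. This has been done when there are at most three sections \cite{Sun,BGMN}, when the slope is less than $2$ \cite{BGN,Mer}, for one more section than the rank \cite{BBN}, and in the Serre dual cases. In each case the proof rests on a description of the bundles by extensions or kernels. Beyond such cases, there are upper bounds of Martens type on the dimension \cite{ABH}, which are in general larger than the expected value. There is also a Petri theorem for the twists of a general bundle by line bundles \cite{Tei14,HHN}; these twists form a family of dimension $g$, whatever the rank.

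This paper answers the dimension and irreducibility questions in every rank $n$, for any degree and number of sections, provided that the expected codimension is at most $(n-1)g$. No description of the bundles is needed. We construct a complete family of bundles that is well behaved at each of its points, and we prove that no locus of small codimension can avoid it.

\subsection{Brill--Noether loci and the Petri map}
Let $C$ be a smooth curve of genus $g \geq 2$, let $n \geq 2$, and denote by $\Bun_{n,d}$ the stack of all vector bundles of rank $n$ and degree $d$ on $C$. Such a bundle has Euler characteristic $\chi = d-n(g-1)$.

\begin{defn}
For $k > \max\{0,\chi\}$, let $\cB(n,d,k) \subset \Bun_{n,d}$ be the locus of bundles $E$ with $h^0(C,E) \geq k$, with its determinantal structure. Its \emph{expected codimension} is
$$u(n,d,k) = k(k-\chi).$$
Let $B(n,d,k)$ be the corresponding subscheme of the moduli space of stable bundles. Its \emph{expected dimension} is $n^2(g-1)+1-u(n,d,k)$.
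\end{defn}

\begin{defn}
The \emph{Petri map} of a bundle $E$ is the multiplication
$$\mu_E: H^0(C,E) \otimes H^0(C,E^\vee \otimes \omega_C) \to H^0(C, \End(E) \otimes \omega_C).$$
Let $\cP(n,d) \subset \Bun_{n,d}$ be the locus where $\mu_E$ is not injective. A smooth curve is a \emph{Petri curve} if the Petri map of every line bundle on it is injective.
\end{defn}

\subsection{Folding a twice-marked curve}
If $\pi: X \to C$ is a cover of degree $n$, then a line bundle $L$ on $X$ has the same cohomology as the rank $n$ bundle $\pi_* L$. Direct images have been a standard way to reduce questions to rank one since \cite{BNR}. For our purposes there are two obstacles. We would like $X$ to be a Petri curve, although curves that cover other curves are quite special. We also need to know that the loci we care about contain direct images. A twice-marked curve provides a way past the first obstacle.

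\begin{defn} \label{def:fold}
Let $(C,p,q)$ be a twice-marked curve, and let $(C_j,p_j,q_j)$, $1 \leq j \leq n$, be copies of it. The \emph{folded chain} of length $n$ is obtained by gluing $q_j$ to $q_{j+1}$ for odd $j<n$, and $p_j$ to $p_{j+1}$ for even $j<n$.
\end{defn}

The folded chain has genus $ng$, and it maps to $C$ with degree $n$ in the manner of a carpenter's rule. Because it is a chain, it inherits the generality of $(C,p,q)$. Because it is a cover, it can be smoothed without moving $C$.

\subsection{Results}
Our main theorem is as follows.

\begin{thm} \label{thm:main}
Fix $g, n \geq 2$, and let $C$ be a general curve of genus $g$. The following hold for all $d$ and all $k > \max\{0,\chi\}$, with $u = u(n,d,k)$.
\begin{enumerate}
\item The locus $\cP(n,d)$ has codimension greater than $(n-1)g$.
\item Every component of $\cB(n,d,k)$ has codimension at least $\min\{u,\ (n-1)g+1\}$.
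\item If $u \leq (n-1)g$, then $\cB(n,d,k)$ is irreducible, reduced and Cohen--Macaulay of codimension $u$. If $u < (n-1)g$, it is also normal.
\end{enumerate}
\end{thm}

\begin{cor} \label{cor:stable}
Let $C$ be as above, and suppose that $u(n,d,k) \leq (n-1)g$. Then $B(n,d,k)$, if nonempty, is irreducible, reduced and Cohen--Macaulay, of the expected dimension. If $u(n,d,k) < (n-1)(g-1)$, then it is nonempty and normal.
\end{cor}

\begin{eg}
In degree $d = n(g-1)$, the locus $B(n,d,k)$ consists of the stable points of multiplicity at least $k$ on the generalized theta divisor \cite{Las}. On a general curve, this set is therefore irreducible of codimension $k^2$ whenever $k^2 < (n-1)(g-1)$.
\end{eg}

We do not determine the dimension of $B(n,d,k)$ for all $(n,d,k)$; the moduli space has dimension $n^2(g-1)+1$, and the loci of larger codimension remain open. On the stack, however, little room is left. In degree $n(g-1)$, Theorem \ref{thm:main} and Proposition \ref{prop:excess} together decide whether $\cB(n,d,k)$ has the expected codimension for all but at most $n$ values of $k$. Part (1) has the right order of magnitude even for semistable bundles, among which the Petri map fails to be injective in codimension at most $n(g+3)+2$ (Proposition \ref{prop:petriFails}).

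The two obstacles mentioned above are removed by the next two theorems.

\begin{thm} \label{thm:cover}
Fix $g,n \geq 2$. A general curve of genus $g$ has a degree $n$ cover, with monodromy group $S_n$, by a Petri curve of genus $ng$.
\end{thm}

\begin{thm} \label{thm:meet}
Let $\pi: X \to C$ be a degree $n \geq 2$ cover of smooth curves, of genera $h$ and $g$, whose monodromy group is doubly transitive. Then every nonempty closed subset of $\Bun_{n,d}$ of codimension at most $h-g$ contains $\pi_* L$ for some line bundle $L$ on $X$.
\end{thm}

Theorem \ref{thm:meet} requires no generality of $C$ or $\pi$, and it applies to all closed subsets, whether or not they are degeneracy loci. As a result, the dimension statement can be deduced from a condition on line bundles on $C$ alone, namely the general transmission of Pflueger \cite{Pfl}, which is recalled in Section \ref{ssec:transmission}.

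\begin{thm} \label{thm:transmission}
Let $C$ be a smooth curve of genus $g \geq 2$. If $(C,p,q)$ has $0$-general transmission for some $p,q \in C$, then part (2) of Theorem \ref{thm:main} holds on $C$ in every rank $n \geq 2$.
\end{thm}

\section*{Conventions}
The ground field is $\CC$. Curves are connected and projective, and $J(X)$ is the Jacobian of $X$. Projective bundles parameterize one-dimensional quotients. The codimension of a closed set is the least codimension of a component, and is infinite if the set is empty. In Theorems \ref{thm:main} and \ref{thm:cover}, ``general'' refers to a dense open subset of $\cM_g$ depending only on $n$.

\section{Determinantal loci in the stack of bundles}
\label{sec:prelim}

This section collects the standard facts that we need. The stack $\Bun_{n,d}$ is irreducible, locally of finite type, and smooth of dimension $n^2(g-1)$. Smoothness has the following consequence, which is checked by passing to a smooth chart and intersecting with the diagonal.

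\begin{lemma} \label{lem:pullback}
Let $f: T \to \Bun_{n,d}$ be a morphism from an irreducible variety, and let $Z \subset \Bun_{n,d}$ be closed and irreducible of codimension $c$. Then every component of $f^{-1}(Z)$ has codimension at most $c$ in $T$.
\end{lemma}

On a small enough smooth chart $U \to \Bun_{n,d}$, cohomology is computed by a matrix of functions $\gamma: U \to \Hom(V,V')$. That is, if $x \in U$ corresponds to $E$, then $\gamma(x)$ has kernel $H^0(C,E)$ and cokernel $H^1(C,E)$. The substack $\cB(n,d,k)$ is defined by minors of $\gamma$. The derivative of $\gamma$ induces a map $T_xU \to \Hom(H^0(C,E),H^1(C,E))$. This is the composition of the Kodaira--Spencer map, which is surjective, with the cup product
\begin{equation} \label{eq:cup}
H^1(C,\End(E)) \to \Hom\big(H^0(C,E),H^1(C,E)\big),
\end{equation}
and \eqref{eq:cup} is Serre dual to $\mu_E$. See \cite[Chapter IV]{ACGH} and \cite[\S 2]{GT}.

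\begin{lemma} \label{lem:determinantal}
Let $u = u(n,d,k)$.
\begin{enumerate}
\item The locus $\cB(n,d,k)$ is nonempty, and each of its components has codimension at most $u$. If all have codimension $u$, then it is Cohen--Macaulay.
\item If $h^0(C,E) = k$ and $\mu_E$ is injective, then $\cB(n,d,k)$ is smooth of codimension $u$ at $E$.
\item The locus $\cP(n,d)$ is closed.
\end{enumerate}
\end{lemma}

\begin{proof}
Any bundle with a line subbundle of large degree lies in $\cB(n,d,k)$. The rest of (1) holds for every determinantal locus in a smooth variety \cite{HE}. By the description above, $\mu_E$ is injective if and only if $\gamma$ is transverse at $x$ to the locus of matrices of the same rank as $\gamma(x)$, which gives (2). This transversality means that the map
$$GL(V') \times U \times GL(V) \to \Hom(V,V'), \qquad (\beta, x', \alpha) \mapsto \beta\, \gamma(x')\, \alpha$$
is a submersion at $(1,x,1)$. That is an open condition on $x$, which gives (3).
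\end{proof}

\begin{lemma} \label{lem:petriPush}
Let $\pi: X \to C$ be a cover of smooth curves, and let $L$ be a line bundle on $X$. If $\mu_L$ is injective, then so is $\mu_{\pi_* L}$.
\end{lemma}

\begin{proof}
Let $E = \pi_* L$, so that $H^i(C,E) = H^i(X,L)$. Multiplication gives a map $\pi_* \cO_X \to \End(E)$, hence a map $H^1(X,\cO_X) \to H^1(C,\End(E))$. Its composition with \eqref{eq:cup} is the cup product for $L$ on $X$, which is surjective by hypothesis. So \eqref{eq:cup} is surjective.
\end{proof}

\section{Direct images meet every locus of small codimension}
\label{sec:meet}

This section proves Theorem \ref{thm:meet}. Fix $\pi: X \to C$ as in that theorem; here $C$ may have any genus. The plan is to write a given bundle as an elementary modification of a direct image. Such modifications are parameterized by a bundle of toric varieties over a Prym variety, and the torus-fixed points are again direct images. We reach a fixed point by pushing a complete subvariety into the boundary one step at a time. Arguments of this shape have been used for moduli of curves by Diaz \cite{Diaz} and for sheaves on surfaces by O'Grady \cite{OG}.

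\subsection{Good points}
The modifications must be made at points where the sheets of $\pi$ can be told apart in the Prym variety.

\begin{defn}
A point $x \in C$ is \emph{good} if $\pi$ is unramified over $x$ and the following holds: for all distinct $y,y' \in \pi^{-1}(x)$ and every abelian subvariety $A$ with $\pi^* J(C) \subseteq A \subsetneq J(X)$, the class of $y-y'$ has infinite order in $J(X)/A$.
\end{defn}

\begin{lemma} \label{lem:good}
All but countably many points of $C$ are good.
\end{lemma}

\begin{proof}
There are countably many abelian subvarieties of $J(X)$, so we may fix $A$. Let $C^\circ \subset C$ be the complement of the branch points, and let
$$D = \{(y,y') \in X \times X:\ y \neq y',\ \pi(y) = \pi(y') \in C^\circ\}.$$
Double transitivity says that $D$ is irreducible. Consider the morphism $\delta: D \to J(X)/A$ given by $\delta(y,y') = y-y'$. If $\delta$ is nonconstant, then its fibers are finite. Since $J(X)/A$ has countably many torsion points, the lemma follows in that case.

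Suppose that $\delta$ is constant, with value $c$. For $y \in \pi^{-1}(C^\circ)$, summing over the other points of its fiber shows that $ny - \pi^*\pi(y)$ has class $(n-1)c$. Hence, for any two points $y_1,y_2 \in \pi^{-1}(C^\circ)$,
$$n(y_1-y_2) \equiv \pi^*\big(\pi(y_1) - \pi(y_2)\big) \equiv 0 \pmod{A}.$$
The classes $y_1-y_2$ generate $J(X)$, and multiplication by $n$ is surjective on $J(X)$. So $A = J(X)$, a contradiction.
\end{proof}

If $\cL$ is a line bundle on a product $T \times X$ and $y \in X$, write $\cL_y$ for its restriction to $T \times \{y\}$, regarded as a line bundle on $T$.

\begin{lemma} \label{lem:separate}
Let $\Gamma$ be a smooth projective curve, and let $\cL$ be a line bundle on $\Gamma \times X$. Suppose that the induced map $\Gamma \to \Pic(X)$ is nonconstant, and that its composition with the norm $\Pic(X) \to \Pic(C)$ is constant. If $y,y'$ are distinct points over a good point of $C$, then $\cL_y \not\cong \cL_{y'}$.
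\end{lemma}

\begin{proof}
The map $y \mapsto \cL_y$ induces a homomorphism $v: J(X) \to J(\Gamma)$. If $v$ were zero, then $\cL$ would be an external tensor product by the seesaw theorem, and $\Gamma \to \Pic(X)$ would be constant. So $v \neq 0$.

The norm of $\cL$ is a line bundle on $\Gamma \times C$, and the seesaw theorem shows that it is an external tensor product. Its restriction to $\Gamma \times \{x\}$ is therefore independent of $x$. For $x \in C^\circ$, this restriction is $\bigotimes_{y \in \pi^{-1}(x)} \cL_y$. It follows that $v \circ \pi^* = 0$.

Thus the identity component $A$ of $\ker v$ satisfies $\pi^* J(C) \subseteq A \subsetneq J(X)$. Every element of $\ker v$ has finite order modulo $A$, so $y-y' \notin \ker v$.
\end{proof}

\begin{lemma} \label{lem:modification}
For every rank $n$ bundle $E$ on $C$, there are a line bundle $L_0$ on $X$, distinct good points $x_1, \ldots, x_N \in C$, and an exact sequence
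$$0 \to E \to \pi_* L_0 \to \CC_{x_1} \oplus \cdots \oplus \CC_{x_N} \to 0.$$
\end{lemma}

\begin{proof}
Take $L_0$ to be the pullback of a line bundle on $C$ of large enough degree that $H = E^\vee \otimes \pi_* L_0$ is globally generated. In the total space of $H$, the maps of corank at least $2$ have codimension $4$, and those of corank $1$ form a smooth hypersurface in the complement. By Bertini's theorem, a general section of $H$ misses the first locus and is transverse to the second. So its determinant has simple zeros, and its cokernel has the stated form.

For each $x \in C$, the sections that are not invertible at $x$ form a proper closed subset of $H^0(C,H)$. By Lemma \ref{lem:good}, a very general section is invertible at every point that is not good.
\end{proof}

\subsection{Descending through the boundary}

\begin{proof}[Proof of Theorem \ref{thm:meet}]
Let $Z$ be the closed subset; we may assume that it is irreducible. Choose $E \in Z$, and choose $L_0$ and $x_1, \ldots, x_N$ as in Lemma \ref{lem:modification}. Let $P \subset \Pic(X)$ be the connected component containing $L_0$ of a fiber of the norm. It is a translate of an abelian variety of dimension $h-g$. Let $\cL$ be a Poincar\'e bundle on $P \times X$. The restriction of $(1 \times \pi)_* \cL$ to $P \times \{x_j\}$ is
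$$V_j = \bigoplus_{y \in \pi^{-1}(x_j)} \cL_y.$$
Define $Q = \PP(V_1) \times_P \cdots \times_P \PP(V_N)$. This is an irreducible projective variety of dimension $h-g+N(n-1)$. We omit pullbacks to $Q$ from the notation. Let $V_j \to T_j$ be the tautological quotients, and let $\lambda_y: \cL_y \to T_j$ be their components, for $y \in \pi^{-1}(x_j)$.

Regard $T_j$ as a sheaf on $Q \times \{x_j\} \subset Q \times C$. The kernel of the surjection $(1 \times \pi)_* \cL \to \bigoplus_j T_j$ is a family of bundles of rank $n$ and degree $d$, so it defines a morphism $f: Q \to \Bun_{n,d}$. By construction $E$ is a member of this family, so $f^{-1}(Z)$ is nonempty. By Lemma \ref{lem:pullback},
\begin{equation} \label{eq:start}
\dim f^{-1}(Z) \geq N(n-1).
\end{equation}

Consider subsets $S \subseteq \pi^{-1}\{x_1, \ldots, x_N\}$ that meet each of the $N$ fibers. For such a set, let $Q_S \subseteq Q$ be the closed locus where $\lambda_y = 0$ for all $y \notin S$. Call $S$ \emph{admissible} if $Q_S \cap f^{-1}(Z)$ contains a nonempty irreducible closed subset $Y$ with
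$$\dim Y \geq \#S - N.$$
The full set is admissible by \eqref{eq:start}. Let $S$ be a minimal admissible set, and let $Y$ be as above.

We claim that $\lambda_y$ is nowhere zero on $Y$ for every $y \in S$. If $y$ is the only point of $S$ in its fiber, this holds because $V_j \to T_j$ is surjective. Otherwise, suppose that $\lambda_y$ vanishes somewhere on $Y$. It is a section of a line bundle, so its zero locus in $Y$ has dimension at least $\dim Y - 1$. Then $S \setminus \{y\}$ is admissible, contrary to minimality. This proves the claim. In particular, each fiber of $Y \to P$ is a complete subvariety of an algebraic torus, and so is finite.

Suppose that $\#S > N$. Then $\dim Y \geq 1$, so there is a nonconstant map $\Gamma \to Y$ from a smooth projective curve, and the composition $\Gamma \to P$ is nonconstant. Moreover, $S$ contains two distinct points $y,y'$ over some $x_j$. By the claim, $\cL_y \cong T_j \cong \cL_{y'}$ on $\Gamma$. This contradicts Lemma \ref{lem:separate}.

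Therefore $S = \{y_1, \ldots, y_N\}$, with one point over each $x_j$. A point of $Y$ lying over $L \in P$ corresponds to the kernel of $\pi_* L \to \bigoplus_j L|_{y_j}$, which is $\pi_*\big(L(-y_1 - \cdots - y_N)\big)$. This bundle lies in $Z$.
\end{proof}

\begin{rem}
For $C = \PP^1$, the theorem says that the closed splitting loci in $\Pic(X)$ of expected codimension at most $h$ are nonempty. That statement is due to Larson \cite{Lar}, who proved it for all covers using intersection theory.
\end{rem}

\section{Folded chains and their smoothings}
\label{sec:fold}

\subsection{Smoothing the folds}
Let $(C,p,q)$ be a smooth twice-marked curve of genus $g$, and let $X_0$ be its folded chain of length $n$. Each end component has one marked point that was not glued; we use these two points to mark $X_0$.

\begin{lemma} \label{lem:smoothing}
Every Zariski open neighborhood of $X_0$ in $\overline{\cM}_{ng,2}$ contains a smooth curve that is a degree $n$ cover of $C$ with monodromy group $S_n$.
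\end{lemma}

\begin{proof}
Choose disjoint coordinate discs $\{|z|<1\}$ in $C$, centered at $p$ and $q$. Away from these discs, $X_0 \to C$ is a trivial cover with sheets numbered $1, \ldots, n$. The two discs of $X_0$ that meet at the node joining $C_j$ to $C_{j+1}$ form the double cover $w^2 = z^2$. For small $t$, replace it by
$$w^2 = z^2 - jt.$$
Over the annulus $\frac12 < |z| < 1$ this still consists of two sheets, $w = \pm z \sqrt{1-jt/z^2}$, so it can be glued in as before. Doing so for $1 \leq j < n$ gives a holomorphic family of twice-marked degree $n$ covers $X_t \to C$ that specializes to $X_0$. For small $t$, the curve $X_t$ lies in the given neighborhood.

For $t \neq 0$ the curve $X_t$ is smooth, and the $2(n-1)$ branch points are distinct. A loop within the appropriate disc around $z = \sqrt{jt}$ alone has monodromy $(j \ \ j+1)$. These transpositions generate $S_n$.
\end{proof}

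\subsection{Elliptic chains}
The next proposition is known. It goes back to Welters \cite{Wel}, who adapted the argument of Eisenbud and Harris \cite{EH}. We give the proof because our chains contain each elliptic curve $n$ times, so it matters that no generality is required beyond the stated condition.

\begin{prop} \label{prop:welters}
Let $X_0$ be a chain of $h \geq 2$ smooth genus $1$ curves. Suppose that on each inner component, the difference of the two nodes is not torsion. Then $X_0$ has a Zariski open neighborhood in $\overline{\cM}_h$ whose smooth members are all Petri curves.
\end{prop}

\begin{proof}
The curves that are not Petri form a closed subset of $\cM_h$. Suppose that $X_0$ is in its closure. After a base change and a resolution of singularities, we obtain a family $\cX$ over $R = \CC[[t]]$ with regular total space, whose generic fiber is smooth and carries a line bundle $L$ and an element $\sigma \neq 0$ of $\ker \mu_L$. The special fiber is a chain $Y_1, \ldots, Y_\ell$, obtained from $X_0$ by inserting chains of rational curves at the nodes. Write $q_i \in Y_i$ and $p_{i+1} \in Y_{i+1}$ for the points that are glued. Choose $p_1$ and $q_\ell$ so that $p_i - q_i$ is not torsion on any genus $1$ component.

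Let $e = \deg L$, and let $L_i$ be an extension of $L$ to $\cX$ with degree $e$ on $Y_i$ and degree $0$ on the other components. We may take $L_{i+1} = L_i(e(Y_1 + \cdots + Y_i))$. The module $V_i = H^0(\cX,L_i)$ is a lattice in $H^0(L)$. A section of $L_i$ that vanishes on $Y_i$ vanishes on the whole special fiber, so $V_i/tV_i$ embeds in $H^0(Y_i,L_i)$. Define $M_i$ and $W_i$ in the same way from $M = \omega \otimes L^{-1}$. Scaling $\sigma$ by a power of $t$ so that it is primitive in $V_i \otimes W_i$, and reducing, we obtain
$$0 \neq \sigma_i \in H^0(Y_i,L_i) \otimes H^0(Y_i,M_i),$$
which lies in the kernel of multiplication.

For $y \in Y_i$, let $\ord_y \sigma_i$ be the multiplicity at $(y,y)$ of $\sigma_i$, regarded as a section on $Y_i \times Y_i$. Choose a basis of $H^0(Y_i,L_i)$ whose members have distinct vanishing orders at $p_i$ and distinct vanishing orders at $q_i$, and do the same for $M_i$. Expand $\sigma_i$ in these bases. For $y \in \{p_i,q_i\}$, the number $\ord_y \sigma_i$ is the minimum of $\ord_y(sr)$ over the terms $s \otimes r$ that occur. Each product $sr$ has $2h-2$ zeros, so
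\begin{equation} \label{eq:component}
\ord_{p_i} \sigma_i + \ord_{q_i} \sigma_i \leq 2h-2.
\end{equation}

At the nodes we have the opposite inequality,
\begin{equation} \label{eq:node}
\ord_{q_i} \sigma_i + \ord_{p_{i+1}} \sigma_{i+1} \geq 2h-2.
\end{equation}
To see this, choose a basis $\{s_a\}$ of $V_i$ and integers $\alpha_a$ such that $\{t^{-\alpha_a} s_a\}$ is a basis of $V_{i+1}$. The section $s_a$ of $L_i$ vanishes to order $\alpha_a$ along $Y_{i+1}$, so its restriction to $Y_i$ vanishes to order at least $\alpha_a$ at $q_i$. The section $t^{-\alpha_a}s_a$ of $L_{i+1}$ vanishes to order $e-\alpha_a$ along $Y_i$, so its restriction to $Y_{i+1}$ vanishes to order at least $e - \alpha_a$ at $p_{i+1}$. Choose $r_b$ and $\beta_b$ likewise for $W_i$ and $W_{i+1}$, and write $\sigma = \sum c_{ab}\, s_a \otimes r_b$. The terms that survive in $\sigma_i$ are those minimizing $\ord_t c_{ab}$. The terms that survive in $\sigma_{i+1}$ are those minimizing $\ord_t c_{ab} + \alpha_a + \beta_b$. So $\alpha_a + \beta_b$ is at least as large for any term of the first kind as for any term of the second kind, and \eqref{eq:node} follows.

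Now let $Y_i$ be the $j$th component of genus $1$. We claim that
\begin{equation} \label{eq:elliptic}
\ord_{p_i} \sigma_i \geq 2j-2 \quad \text{implies} \quad \ord_{q_i} \sigma_i \leq 2h-2j-2.
\end{equation}
The bundle $L_i \otimes M_i$ extends $\omega$ and has all of its degree on $Y_i$, so it restricts to $\cO_{Y_i}((2j-2)p_i + (2h-2j)q_i)$. If \eqref{eq:elliptic} fails, then for every term $s \otimes r$ of $\sigma_i$, the divisor of $sr$ contains $(2j-2)p_i + (2h-2j-1)q_i$. The remaining zero is linearly equivalent to $q_i$, so it is $q_i$. Thus $s$ and $r$ vanish only at $p_i$ and $q_i$. Since $p_i-q_i$ is not torsion, a line bundle on $Y_i$ has at most one such section up to scale. So $\sigma_i$ has a single term, and cannot lie in the kernel of multiplication. This proves \eqref{eq:elliptic}.

The hypothesis of \eqref{eq:elliptic} is trivial for $j=1$. If it holds for some $j<h$, then \eqref{eq:elliptic} and \eqref{eq:node} give $\ord_{p_{i+1}} \sigma_{i+1} \geq 2j$. This bound passes across rational components by \eqref{eq:component} and \eqref{eq:node}, so the hypothesis holds for $j+1$. At $j=h$ we find $\ord_{q_\ell} \sigma_\ell \leq -2$, which is absurd.
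\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cover}]
Forming the folded chain, forgetting its marked points, and stabilizing defines a morphism $\overline{\cM}_{g,2} \to \overline{\cM}_{ng}$. Apply it to a chain of $g$ curves of genus $1$, marked at its two ends, such that the two special points on each component have non-torsion difference. The result is a chain of $ng$ curves of genus $1$ to which Proposition \ref{prop:welters} applies. The preimage of the neighborhood given by that proposition is a nonempty open subset of the irreducible stack $\overline{\cM}_{g,2}$. So for general $(C,p,q)$, the folded chain has a neighborhood whose smooth members are Petri curves. Now apply Lemma \ref{lem:smoothing}.
\end{proof}

\subsection{General transmission} \label{ssec:transmission}
If only dimensions are wanted, there is no need to degenerate $C$. We recall the relevant notions from \cite{Pfl}. Let $\tau$ be a permutation of $\ZZ$ that changes the sign of finitely many integers. The \emph{transmission locus} $W^\tau(C,p,q)$ consists of the line bundles $L$ of degree $g + \#\{j \geq 0: \tau(j) < 0\} - \#\{j<0: \tau(j) \geq 0\}$ such that
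$$h^0(C,L(ap-bq)) \geq \#\{j \geq b:\ \tau(j) \leq a\} \quad \text{for all } a,b \in \ZZ.$$
One says that $(C,p,q)$ has \emph{$0$-general transmission} if, for every $\tau$, the codimension of this locus is at least the number of inversions of $\tau$. These definitions are extended in \cite[\S 3]{Pfl} to chains marked at their two ends, where gluing corresponds to the Demazure product of permutations. We use the following facts.
\begin{enumerate}
\item The map $L \mapsto \omega_C(p+q) \otimes L^{-1}$ identifies $W^\tau(C,p,q)$ with $W^{\tau^{-1}}(C,q,p)$ \cite[\S\S 2--3]{Pfl}.
\item A chain has $0$-general transmission if each of its components does \cite[\S 3]{Pfl}.
\item The dimension of $W^\tau$ is upper semicontinuous on the locus of twice-marked chains, which includes the smooth curves \cite[\S 5]{Pfl}.
\item For $r \geq 0$ and $h-e+r>0$, there is a permutation $\tau$ with $(r+1)(h-e+r)$ inversions such that $W^\tau = W^r_e$ on every smooth twice-marked curve of genus $h$ \cite[\S 6]{Pfl}.
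\end{enumerate}

\begin{prop} \label{prop:transmissionCover}
Suppose that $(C,p,q)$ has $0$-general transmission. Let $n \geq 2$, $r \geq 0$ and $e < ng+r$. Then $C$ has a smooth degree $n$ cover $X$ of genus $ng$, with monodromy group $S_n$, such that $W^r_e(X)$ has codimension at least $(r+1)(ng-e+r)$.
\end{prop}

\begin{proof}
The permutations $\tau$ and $\tau^{-1}$ have equally many inversions, so $(C,q,p)$ has $0$-general transmission by (1). The components of the folded chain are alternately $(C,p,q)$ and $(C,q,p)$, so the chain has $0$-general transmission by (2). By (3) and (4), the bound holds for all smooth curves in a neighborhood of it. Lemma \ref{lem:smoothing} supplies the cover.
\end{proof}

\section{Brill--Noether loci in higher rank}
\label{sec:BN}

Let $\pi: X \to C$ be a smooth degree $n$ cover of genus $ng$ with monodromy group $S_n$, and let $e = d+n-1$. Comparing Euler characteristics shows that $\pi_* L$ has degree $d$ exactly when $L$ has degree $e$. So direct image gives a morphism
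$$\phi: \Pic^e(X) \to \Bun_{n,d}, \quad \text{with} \quad \phi^{-1}\big(\cB(n,d,k)\big) = W^{k-1}_e(X).$$
The two loci have the same expected codimension, since $k(ng-e+k-1) = u(n,d,k)$. Theorem \ref{thm:meet} and Lemma \ref{lem:pullback} together give the following.

\begin{cor} \label{cor:test}
If $Z \subset \Bun_{n,d}$ is closed and irreducible of codimension $c \leq (n-1)g$, then $\phi^{-1}(Z)$ is nonempty, of codimension at most $c$.
\end{cor}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:cover}, we may take $X$ to be a Petri curve. Write $\cB = \cB(n,d,k)$ and $W = W^{k-1}_e(X)$. Since $X$ is Petri, $W$ is empty if $u > ng$, has pure codimension $u$ otherwise, and is irreducible if $u < ng$ (\cite{FL}; see \cite[Chapters IV and V]{ACGH}).

The locus $\cP(n,d)$ is closed, and $\phi^{-1}(\cP(n,d))$ is empty by Lemma \ref{lem:petriPush}. By Corollary \ref{cor:test}, it has no component of codimension at most $(n-1)g$. This proves (1).

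Let $Z$ be a component of $\cB$ of codimension $c \leq (n-1)g$. Then $\phi^{-1}(Z)$ is a nonempty subset of $W$ whose codimension in $\Pic^e(X)$ is at most $c$. Hence $c \geq u$. This proves (2).

Now suppose that $u \leq (n-1)g$. By (2) and Lemma \ref{lem:determinantal}, $\cB$ is Cohen--Macaulay of pure codimension $u$. The locus $W$ is irreducible of codimension $u$, and it contains a line bundle $L$ with $h^0(X,L) = k$, because $W^k_e(X)$ has larger codimension. For \emph{every} component $Z$ of $\cB$, the closed subset $\phi^{-1}(Z) \subseteq W$ is nonempty and has codimension at most $u$ in $\Pic^e(X)$, so it is all of $W$. Thus every component of $\cB$ contains $\pi_* L$. But $\cB$ is smooth at $\pi_* L$, by Lemmas \ref{lem:determinantal} and \ref{lem:petriPush}. So there is only one component, and it is generically reduced. Being Cohen--Macaulay, $\cB$ is reduced.

Finally, the singular locus of $\cB$ is contained in $\cP(n,d) \cup \cB(n,d,k+1)$. We have $u(n,d,k+1) \geq u+3$. If $u < (n-1)g$, then (1) and (2) show that this union has codimension at least $u+2$ in $\Bun_{n,d}$. So $\cB$ is normal by Serre's criterion.
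\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transmission}]
The proof of (2) above uses only that $W^{k-1}_e(X)$ has codimension at least $u$. For each $n,d,k$, Proposition \ref{prop:transmissionCover} provides such a cover.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:stable}]
The stable bundles form an open substack of $\Bun_{n,d}$, which is a $\mathbb{G}_m$-gerbe over the moduli space. So everything except nonemptiness follows from Theorem \ref{thm:main}.

The stack of pairs $F \subset E$, where $E \in \Bun_{n,d}$ and $F$ is a subbundle of rank $j$ and degree $\delta$, has dimension
$$n^2(g-1) - j(n-j)(g-1) - (n\delta - jd),$$
and it is representable over $\Bun_{n,d}$. A bundle that is not stable has such a subbundle with $0<j<n$ and $n\delta \geq jd$. So these bundles form a locus of codimension at least $(n-1)(g-1)$, which cannot contain $\cB(n,d,k)$ when $u(n,d,k) < (n-1)(g-1)$.
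\end{proof}

\section{Limits of the range}
\label{sec:sharp}

We now compare the range of Theorem \ref{thm:main} with two standard sources of failure. For simplicity we take $d = n(g-1)$, so that $u(n,d,k) = k^2$.

\begin{prop} \label{prop:excess}
On any curve of genus $g \geq 2$, the locus $\cB(n,n(g-1),k)$ has codimension at most $(n-1)(g-1)+nk$. In particular, it has a component of excess dimension whenever $k > \sqrt{(n-1)g} + n$.
\end{prop}

\begin{proof}
Consider the bundles with a line subbundle of degree $\delta = g-1+k$ and semistable quotient. They form a Harder--Narasimhan stratum, of codimension $(n-1)(g-1) + n\delta - d = (n-1)(g-1)+nk$ \cite[\S 7]{AB}. By Riemann--Roch, the line subbundle alone has at least $k$ sections. If $k > \sqrt{(n-1)g}+n$, then $k(k-n) > (n-1)g$, so this codimension is less than $k^2$.
\end{proof}

Since Theorem \ref{thm:main} covers $k \leq \sqrt{(n-1)g}$, at most $n$ values of $k$ are undecided. The bundles just used are unstable, but the Petri map also fails to be injective on semistable bundles in a comparable codimension. The following construction extends a rank two example of Teixidor i Bigas (see \cite[\S 2]{GT}).

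\begin{prop} \label{prop:petriFails}
On any curve of genus $g \geq 4$, the semistable part of $\cP(n,n(g-1))$ is nonempty, of codimension at most $n(g+3)+2$.
\end{prop}

\begin{proof}
Let $A$ be a line bundle of degree $\delta = \lfloor (g+3)/2 \rfloor \leq g-1$ with two independent sections $s_0,s_1$. Let $Z$ be the locus of bundles $E$ that admit nonzero maps $\alpha: A \to E$ and $\beta: A \to E^\vee \otimes \omega_C$. For such a bundle,
$$\alpha(s_0) \otimes \beta(s_1) - \alpha(s_1) \otimes \beta(s_0)$$
is a nonzero element of $\ker \mu_E$. Each of the two conditions is determinantal, of expected codimension $n\delta+1$. So every component of $Z$ has codimension at most $2n\delta+2 \leq n(g+3)+2$.

It remains to find a semistable point of $Z$. Let $D$ be an effective divisor of degree $g-1-\delta$, and take the direct sum of $A(D)$, $\omega_C \otimes A^{-1}(-D)$, and any $n-2$ further line bundles of degree $g-1$.
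\end{proof}

\section{Questions}
\label{sec:questions}

Theorem \ref{thm:main} and Proposition \ref{prop:petriFails} leave a gap of about $g$ in the codimension of the Petri locus.

\begin{qu}
On a general curve, is the Petri map of a semistable bundle of rank $n$ injective outside a locus of codimension greater than $ng$?
\end{qu}

For $n=1$ this is Gieseker's theorem. Theorem \ref{thm:meet} treats stable and unstable bundles alike, so a proof would need some further input.

\begin{qu}
Let $C$ be general, and suppose that $k \geq n$ and $\chi \leq 0$. Is the codimension of $\cB(n,d,k)$ always equal to
$$\min\big\{ k(k-\chi),\ (n-1)(g-1)+nk-\chi \big\}?$$
\end{qu}

The second term is the codimension of the stratum in which a single nonspecial line subbundle carries all $k$ sections, as in Proposition \ref{prop:excess}.

Finally, our covers have the same genus as the product $J(C)^n$ has dimension, and this limits the method to codimension linear in $n$. For stable bundles the truth may be much better.

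\begin{qu}
For fixed $n$, let $c_n$ be the supremum of the numbers $c$ such that, on a general curve of large genus $g$, every nonempty $B(n,d,k)$ with $u(n,d,k) \leq cg$ is irreducible of the expected dimension. Corollary \ref{cor:stable} shows that $c_n \geq n-1$. Does $c_n/n$ tend to infinity?
\end{qu}

\begin{thebibliography}{BGMN03}

\bibitem[ACGH85]{ACGH}
E. Arbarello, M. Cornalba, P. Griffiths, and J. Harris, \emph{Geometry of algebraic curves, Volume I}, Springer, 1985.

\bibitem[ABH24]{ABH}
P. Asefi Nazarlou, A. Bajravani, and G. H. Hitching, \emph{Martens and Mumford theorems for higher rank Brill--Noether loci}, arXiv:2412.12719.

\bibitem[AB83]{AB}
M. F. Atiyah and R. Bott, \emph{The Yang--Mills equations over Riemann surfaces}, Philos. Trans. Roy. Soc. London Ser. A \textbf{308} (1983).

\bibitem[BNR89]{BNR}
A. Beauville, M. S. Narasimhan, and S. Ramanan, \emph{Spectral curves and the generalised theta divisor}, J. Reine Angew. Math. \textbf{398} (1989).

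\bibitem[BBN08]{BBN}
U. N. Bhosle, L. Brambila-Paz, and P. E. Newstead, \emph{On coherent systems of type $(n,d,n+1)$ on Petri curves}, Manuscripta Math. \textbf{126} (2008).

\bibitem[BGMN03]{BGMN}
S. B. Bradlow, O. Garc\'ia-Prada, V. Mu\~noz, and P. E. Newstead, \emph{Coherent systems and Brill--Noether theory}, Internat. J. Math. \textbf{14} (2003).

\bibitem[BGN97]{BGN}
L. Brambila-Paz, I. Grzegorczyk, and P. E. Newstead, \emph{Geography of Brill--Noether loci for small slopes}, J. Algebraic Geom. \textbf{6} (1997).

\bibitem[Dia84]{Diaz}
S. Diaz, \emph{A bound on the dimensions of complete subvarieties of $\mathcal{M}_g$}, Duke Math. J. \textbf{51} (1984).

\bibitem[EH83]{EH}
D. Eisenbud and J. Harris, \emph{A simpler proof of the Gieseker--Petri theorem on special divisors}, Invent. Math. \textbf{74} (1983).

\bibitem[FL81]{FL}
W. Fulton and R. Lazarsfeld, \emph{On the connectedness of degeneracy loci and special divisors}, Acta Math. \textbf{146} (1981).

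\bibitem[Gie82]{Gie}
D. Gieseker, \emph{Stable curves and special divisors: Petri's conjecture}, Invent. Math. \textbf{66} (1982).

\bibitem[GH80]{GH}
P. Griffiths and J. Harris, \emph{On the variety of special linear systems on a general algebraic curve}, Duke Math. J. \textbf{47} (1980).

\bibitem[GT08]{GT}
I. Grzegorczyk and M. Teixidor i Bigas, \emph{Brill--Noether theory for stable vector bundles}, arXiv:0801.4740.

\bibitem[HHN18]{HHN}
G. H. Hitching, M. Hoff, and P. E. Newstead, \emph{Nonemptiness and smoothness of twisted Brill--Noether loci}, arXiv:1804.01260.

\bibitem[HE71]{HE}
M. Hochster and J. A. Eagon, \emph{Cohen--Macaulay rings, invariant theory, and the generic perfection of determinantal loci}, Amer. J. Math. \textbf{93} (1971).

\bibitem[Lar21]{Lar}
H. K. Larson, \emph{A refined Brill--Noether theory over Hurwitz spaces}, Invent. Math. \textbf{224} (2021).

\bibitem[Las91]{Las}
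Y. Laszlo, \emph{Un th\'eor\`eme de Riemann pour les diviseurs th\^eta sur les espaces de modules de fibr\'es stables sur une courbe}, Duke Math. J. \textbf{64} (1991).

\bibitem[Mer99]{Mer}
V. Mercat, \emph{Le probl\`eme de Brill--Noether pour des fibr\'es stables de petite pente}, J. Reine Angew. Math. \textbf{506} (1999).

\bibitem[New21]{New}
P. E. Newstead, \emph{Higher rank Brill--Noether theory and coherent systems: open questions}, arXiv:2108.08169.

\bibitem[O'G96]{OG}
K. G. O'Grady, \emph{Moduli of vector bundles on projective surfaces: some basic results}, Invent. Math. \textbf{123} (1996).

\bibitem[Pfl26]{Pfl}
N. Pflueger, \emph{Transmission permutations and Demazure products in Hurwitz--Brill--Noether theory}, arXiv:2604.03895.

\bibitem[Sun87]{Sun}
N. Sundaram, \emph{Special divisors and vector bundles}, Tohoku Math. J. \textbf{39} (1987).

\bibitem[Tei91]{Tei91}
M. Teixidor i Bigas, \emph{Brill--Noether theory for stable vector bundles}, Duke Math. J. \textbf{62} (1991).

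\bibitem[Tei14]{Tei14}
M. Teixidor i Bigas, \emph{Injectivity of the Petri map for twisted Brill--Noether loci}, Manuscripta Math. \textbf{145} (2014).

\bibitem[Wel85]{Wel}
G. E. Welters, \emph{A theorem of Gieseker--Petri type for Prym varieties}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{18} (1985).

\end{thebibliography}

\end{document}
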